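\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\Var}{Var}

\title{Exchangeable coalescents and branching processes\\ in a common environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We couple an arbitrary $\Xi$-coalescent with a continuous-state branching process by running both in the same Poisson environment. Given the environment, the expected number of blocks and the expected number of surviving families differ by at most one, at every time. The equivalence between coming down from infinity and extinction thus extends from $\Lambda$-coalescents to all exchangeable coalescents. We deduce a necessary and sufficient condition on $\Xi$ for coming down from infinity, in terms of a capacity, and show that the series condition of Herriger and M\"ohle is not necessary. We also determine which $\Xi$-coalescents have a deterministic speed of coming down from infinity, which answers a question of Limic.
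\end{abstract}

\section{Introduction and main results}

Exchangeable coalescents, or \emph{$\Xi$-coalescents}, describe the genealogy of large neutral populations. They are due to M\"ohle and Sagitov \cite{MS} and Schweinsberg \cite{SchXi}. They include the $\Lambda$-coalescents of Pitman \cite{Pit} and Sagitov \cite{Sag}, in which only one group of blocks merges at a time. A coalescent started from infinitely many blocks \emph{comes down from infinity} if, almost surely, its number of blocks $N(t)$ is finite for all $t>0$.

For $\Lambda$-coalescents, Schweinsberg \cite{SchLa} found a criterion for this property. Bertoin and Le Gall \cite{BLG3} noticed that it is equivalent to Grey's condition \cite{Grey} for the extinction of a continuous-state branching process (CSBP). Berestycki, Berestycki and Limic \cite{BBL} explained the equivalence by a coupling, which compares the one-dimensional marginals of the two genealogies at small times, up to factors $1\pm\eps$ in time and space. In \cite{BBL1} they proved by a martingale method that $N(t)\sim v(t)$ almost surely, for an explicit function $v$. Limic and Talarczyk found the limit law of the fluctuations when $\Lambda$ has a power-law density near $0$ \cite{LT1} or an atom at $0$ \cite{LT2}.

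For general $\Xi$, the criteria of Schweinsberg \cite{SchXi} and of Herriger and M\"ohle \cite{HM}, and the speed found by Limic \cite{Lim}, all need additional hypotheses. Limic also remarks that a branching process approach seems difficult to implement in this setting.

Our goal is to carry out such an approach for every $\Xi$. The idea is to condition on the times and sizes of the merger events, and to use them as a random environment for the branching process. The comparison then becomes a pair of inequalities, valid at all times, with an additive error of one. To our knowledge this is new for $\Lambda$-coalescents as well.

\subsection{Coalescents and CSBPs in random environment}

Let $\Delta=\{x=(x_1,x_2,\ldots): x_1\ge x_2\ge\cdots\ge0,\ \sum_i x_i\le1\}$, and write $x_0=1-\sum_{i\ge1}x_i$ and $\|x\|^2=\sum_{i\ge1}x_i^2$. Let $\Xi$ be a finite nonzero measure on $\Delta$, and set
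\[
a=\Xi(\{0\}),\qquad \nu(dx)=\mathbf 1_{\{x\ne0\}}\|x\|^{-2}\,\Xi(dx).
\]
Let $\pi$ be a Poisson point process on $\R\times\Delta$ with intensity $dt\otimes\nu(dx)$. The $\Xi$-coalescent starts from the partition of $\N$ into singletons and evolves as follows \cite{SchXi}. At each atom $(t,x)$ of $\pi$ with $t>0$, every block independently takes color $i\ge1$ with probability $x_i$, or stays uncolored with probability $x_0$. Blocks of the same color merge. In addition, each pair of blocks merges at rate $a$. The $\Lambda$-coalescents are those for which $x_2=0$ for $\Xi$-almost all $x$. We write $N^n(t)$ for the number of blocks that meet $\{1,\ldots,n\}$, so that $N=N^\infty$. We write $\P^\pi$ and $\E^\pi$ for probability and expectation given $\pi$.

For $x\in\Delta$ and $q\ge0$, let
\begin{equation}\label{f}
f_x(q)=x_0q+\sum_{i\ge1}(1-e^{-qx_i}),\qquad
\psi(q)=\frac a2q^2+\int_\Delta\bigl(q-f_x(q)\bigr)\,\nu(dx).
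\end{equation}
Let $(V_t(q),t\ge0)$ start from $q$, jump from $V$ to $f_x(V)$ at each atom $(t,x)$ of $\pi$, and have drift $-aV^2/2$. Put $V_t=V_t(\infty)=\sup_qV_t(q)$.

The functions $V_t(\cdot)$ are the Laplace exponents of a CSBP $Z$ in the environment $\pi$, read in the opposite direction of time (see Section~\ref{Sprelim}). At an atom $x$, a population of size $z$ is replaced by one of size $x_0z+\sum_ix_iP_i$, where the $P_i$ are independent Poisson variables of mean $z$. Given $\pi$, the number of families of a unit initial mass that survive the time interval in question is Poisson with mean $V_t$.

Averaging the branching mechanism of $Z$ over the environment gives $\psi$, which for $\Lambda$-coalescents is the mechanism used in \cite{BBL,BLG3}. Grey's condition for it reads
\begin{equation}\label{grey}
\int_1^\infty\frac{dq}{\psi(q)}<\infty .
\end{equation}
When \eqref{grey} holds, we set $u(q)=\int_q^\infty dp/\psi(p)$ and let $v$ be the inverse function of $u$.

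\subsection{Main results}

\begin{theorem}\label{Tcomp}
Let $\Xi$ be arbitrary. Almost surely, for all $t\ge0$ and all $n\in\N\cup\{\infty\}$,
\begin{equation}\label{mean}
V_t(n)\le\E^\pi[N^n(t)]\le V_t(n)+1 .
\end{equation}
If $m=\E^\pi[N^n(t)]$ is finite, then
\begin{equation}\label{pgf}
\E^\pi\bigl[z^{N^n(t)}\bigr]\le e^{m(z-1)}\qquad\text{for all }z\ge0,
\end{equation}
while if $V_t=\infty$, then $\P^\pi(N(t)=\infty)=1$. In particular, the coalescent comes down from infinity if and only if $V_t<\infty$ almost surely for all $t>0$. In that case, almost surely,
\begin{equation}\label{lil}
\limsup_{t\to0}\frac{|N(t)-V_t|}{\sqrt{2V_t\log\log V_t}}\le1
\qquad\text{and}\qquad
\lim_{t\to0}tN(t)=\frac2a\in(0,\infty].
\end{equation}
\end{theorem}

Both bounds in \eqref{mean} are sharp. If $a=0$ and the only atom in $(0,t]$ has $k$ coordinates equal to $1/k$, then $N(t)=V_t=k$. On the other hand, for finite $n$ we have $V_t(n)\to0$ as $t\to\infty$, whereas $N^n(t)\ge1$. The power $V_t^{1/2}$ in \eqref{lil} cannot be lowered: for Kingman's coalescent $V_t=2/t$, and $N(t)$ has Gaussian fluctuations of that order \cite{LT2}. For the $\Lambda$-coalescents of \cite{LT1}, $N(t)-v(t)$ is of order $v(t)^{1/(1+\beta)}$ with $0<\beta<1$, so $V_t$ captures these fluctuations pathwise. The last limit in \eqref{lil} shows that Kingman's coalescent is the fastest of all $\Xi$-coalescents with $\Xi(\Delta)=1$, a point left open in \cite{Lim}.

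We next turn Theorem~\ref{Tcomp} into a condition on $\Xi$. Let $\Delta_f$ be the set of $x$ with $x_1+\cdots+x_k=1$ for some $k$. If $a>0$ or $\nu(\Delta_f)=\infty$, the coalescent comes down from infinity \cite{SchXi}. A part of $\nu$ of finite mass has no effect near time $0$. So there is no loss in assuming that $a=0$ and $\Xi(\Delta_f)=0$.

Schweinsberg \cite{SchXi} showed that a series condition equivalent to \eqref{grey} is sufficient for coming down from infinity. It is necessary if $\nu(x_0<\eps)<\infty$ for some $\eps>0$, but not in general. Herriger and M\"ohle \cite{HM} found the weaker sufficient condition
\begin{equation}\label{HMcond}
\sum_{n\ge2}\frac1{\delta(n)}<\infty,\qquad\text{where }
\delta(n)=-n\int_\Delta\log\frac{F_x(n)}n\,\nu(dx)
\end{equation}
and $F_x(n)=x_0n+\sum_{i\ge1}(1-(1-x_i)^n)$. They conjectured that their criterion is sharp for the full class of exchangeable coalescents.

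Call a probability measure $\mu$ on $[1,\infty)$ \emph{admissible} if it has compact support and a bounded density. Define its energy, and the capacity of $\Xi$, by
\[
\cE(\mu)=\iint_{p<q}\nu\{x:f_x(q)<p\}\,\mu(dp)\,\mu(dq),\qquad
\Capa(\Xi)=\Bigl(\inf_{\mu\text{ admissible}}\cE(\mu)\Bigr)^{-1}.
\]

\begin{theorem}\label{Tcap}
Assume that $a=0$ and $\Xi(\Delta_f)=0$. The following are equivalent:
\begin{enumerate}
\item[(i)] the $\Xi$-coalescent comes down from infinity;
\item[(ii)] the process $Z$, started from $1$, becomes extinct almost surely;
\item[(iii)] $\Capa(\Xi)<\infty$.
\end{enumerate}
Moreover, the time $\zeta=\inf\{t:N(t)=1\}$ satisfies $\frac1{40}\Capa(\Xi)\le\E\zeta\le5\Capa(\Xi)$.
\end{theorem}

For $\Lambda$-coalescents, (iii) reduces to \eqref{grey} (Remark~\ref{Rgrey}), so Theorem~\ref{Tcap} contains Theorem~1 of \cite{BBL}. In the Appendix we show that \eqref{HMcond} is \emph{not} necessary. We also explain there why the criterion is variational: the problem contains that of deciding whether the effective conductances of an arbitrary sequence of finite trees are summable.

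By \eqref{lil}, the random function $V$ is always a speed of coming down from infinity. Limic \cite{Lim} proved that the deterministic function $v$ is one too, provided \eqref{grey} holds and $\int(1-x_0)^2\nu(dx)<\infty$. She asked whether a deterministic speed can exist when \eqref{grey} fails, or when the coalescent comes down faster than $v$. The problem of separating deterministic from random descent is raised again in \cite{GMSS}. To state the answer, take $a=0$ (otherwise \eqref{lil} gives the speed) and define
\[
\rho_x(q)=1-\frac{f_x(q)}q,\quad h(q)=\frac{\psi(q)}q,\quad
\sigma^2(q)=\int\rho_x(q)^2\,\nu(dx),\quad D_x(q)=\int_{f_x(q)}^q\frac{dp}{\psi(p)}.
\]
Under \eqref{grey}, $h$ increases from $0$ to $\infty$. We may then define $s_k$ by $h(v(s_k))=2^k$, and set $B_k=(s_{k+1},s_k]$ and
\begin{gather*}
J(t)=\int_0^tds\int\nu(dx)\,\bigl[1\wedge h(v(t))D_x(v(s))\bigr]^2,\\
X_k=\sum_{(s,x)\in\pi,\ s\in B_k}\rho_x(v(s))-\int_{B_k}h(v(s))\,ds .
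\end{gather*}
The $X_k$ are independent, centered and infinitely divisible, with explicit L\'evy measures.

\begin{theorem}\label{Tspeed}
Assume that $a=0$. All limits below are as $t\to0$.
\begin{enumerate}
\item[(i)] If $N(t)/w(t)\to1$ in probability for some deterministic $w:(0,\infty)\to(0,\infty)$, then \eqref{grey} holds and $w(t)\sim v(t)$.
\item[(ii)] Under \eqref{grey}, $N(t)/v(t)\to1$ in probability if and only if $J(t)\to0$.
\item[(iii)] Under \eqref{grey}, $N(t)/v(t)\to1$ almost surely if and only if $\sum_k\P(|X_k|>\eps)<\infty$ for all $\eps>0$.
\end{enumerate}
\end{theorem}

Thus the answer to Limic's question is negative. By Chebyshev's inequality, the condition in (iii) holds if $\int_0^1\sigma^2(v(s))\,ds<\infty$. Since $\sigma^2\le\int(1-x_0)^2\nu(dx)$, this recovers the almost sure speeds of \cite{BBL1,Lim}.

\medskip
\emph{Organization of the paper.} Section~\ref{Sprelim} constructs $V$ and $Z$. Section~\ref{Scomp} proves Theorem~\ref{Tcomp}. From then on we work with the one-dimensional monotone process $V$, and prove Theorems~\ref{Tcap} and~\ref{Tspeed} in Sections~\ref{Scap} and~\ref{Sspeed}. The examples are in the Appendix.

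\section{Preliminaries}\label{Sprelim}

\subsection{Elementary inequalities}

The function $f_x$ is a Bernstein function with $f_x(0)=0$ and $f_x'(0)=1$. In particular it is nondecreasing, concave and $1$-Lipschitz, and $\psi$ is increasing and convex.

\begin{lemma}
For $x\in\Delta$ and $q>0$,
\begin{equation}\label{fbounds}
0\le q-f_x(q)\le\tfrac12q^2\|x\|^2,\qquad \frac1{f_x(q)}\le\frac1q+\|x\|^2 .
\end{equation}
Suppose that $a=0$, and let $\kappa(q)=qh'(q)$. For all $c,p,q>0$,
\begin{gather}
(1\wedge c)\rho_x(q)\le\rho_x(cq)\le(1\vee c)\rho_x(q),\quad\text{and likewise for }h,\label{H1}\\
(1-1/c)\,\kappa(q)\le h(cq)-h(q)\le(c-1)\,\kappa(q),\label{H2}\\
\log\frac qp\le h(q)\int_p^q\frac{dr}{\psi(r)}\le\frac qp-1 .\label{H3}
\end{gather}
\end{lemma}

\begin{proof}
The first bound follows from $0\le e^{-y}-1+y\le y^2/2$. Since $1-e^{-y}\ge y/(1+y)$, Jensen's inequality gives
\[
\frac{f_x(q)}q\ge x_0+\sum_{i\ge1}\frac{x_i}{1+qx_i}\ge\frac1{1+q\|x\|^2}.
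\]
The function $\rho_x(q)=\sum_{i\ge1}x_i\int_0^1(1-e^{-qx_is})\,ds$ is nondecreasing and concave, and vanishes at $0$. The same holds for $h=\int\rho_x\,\nu(dx)$. This gives \eqref{H1} and the upper bound in \eqref{H2}. The lower bound in \eqref{H2} holds because $q^2h'(q)=q\psi'(q)-\psi(q)$ is nondecreasing. Finally, $h(q)/\psi(r)$ lies between $1/r$ and $q/r^2$ by \eqref{H1}, and integration gives \eqref{H3}.
\end{proof}

\subsection{The flow and the branching process}

Call \emph{environment} any countable set $\pi\subset\R\times\Delta$, with distinct times, such that
\[
U(s,t):=\sum_{(r,x)\in\pi,\ s<r\le t}\|x\|^2<\infty\qquad\text{for all }s\le t.
\]
The Poisson process is almost surely an environment. The coalescent is well defined in any environment, because an atom $x$ causes a merger among $n$ given blocks with probability at most $\binom n2\|x\|^2$. The idea of working with a fixed point process is taken from \cite{BBL}. Coalescents conditioned on $\pi$ also arise as quenched limits in \cite{ABFW}.

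\begin{proposition}\label{Pflow}
In any environment there are Bernstein functions $V_{s,t}$, $s\le t$, with $V_{s,t}(0)=0$ and $V_{s,t}'(0)=1$, such that $V_{r,t}=V_{s,t}\circ V_{r,s}$ for $r\le s\le t$ and
\begin{gather}
V_{s,t}(q)=q-\frac a2\int_s^tV_{s,r}(q)^2\,dr-\sum_{(r,x)\in\pi,\ s<r\le t}\bigl[V_{s,r-}(q)-f_x(V_{s,r-}(q))\bigr],\label{Veq}\\
\frac1q+\frac a2(t-s)\le\frac1{V_{s,t}(q)}\le\frac1q+\frac a2(t-s)+U(s,t).\label{Vrecip}
\end{gather}
\end{proposition}

\begin{proof}
If there are finitely many atoms, apply the maps $f_x$ in order of time, and apply $q\mapsto q/(1+aqr/2)$ over each gap of length $r$. Compositions of Bernstein functions are Bernstein, and \eqref{Vrecip} follows from \eqref{fbounds}. All these maps are $1$-Lipschitz and lie below the identity. Hence inserting an atom $x$ changes the value at $q$ by at most $q^2\|x\|^2/2$. The flows built from the atoms with $\|x\|>\eps$ therefore converge locally uniformly as $\eps\to0$, and the stated properties pass to the limit.
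\end{proof}

We set $V_t(q)=V_{0,t}(q)$. The path $t\mapsto V_t$ is nonincreasing and right-continuous, being a supremum of such paths. It satisfies $V_t=V_{s,t}(V_s)$, and $V_t\to\infty$ as $t\to0$ by \eqref{Vrecip}. By concavity,
\begin{equation}\label{loglip}
(1\wedge c)V_{s,t}(q)\le V_{s,t}(cq)\le(1\vee c)V_{s,t}(q),\qquad c>0,
\end{equation}
and the same holds for $f_x$.

Given $\pi$, let $Z$ be the Markov process on $[0,\infty)$ with transitions
\[
\E^\pi\bigl[e^{-qZ_t}\mid Z_s=z\bigr]=\exp\bigl(-zV_{-t,-s}(q)\bigr),\qquad s\le t.
\]
These kernels exist and are consistent by Proposition~\ref{Pflow}. They define a CSBP in varying environment; see \cite{BS,FL} for the general theory. If $Z_{-t}=1$, then $Z_0$ has Laplace exponent $V_t(\cdot)$. When $V_t<\infty$, it is thus a sum of a Poisson$(V_t)$ number of positive family sizes. Starting instead from $Z_0=1$ and averaging over the Poisson environment, we get
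\begin{equation}\label{ext}
\P(Z_t=0)=\E\bigl[e^{-V_t}\bigr].
\end{equation}

\subsection{Hitting times}

Let $\pi$ be Poisson and $a=0$. Then $V_\cdot(q)$ is a strong Markov process which, by \eqref{Veq}, moves only by jumps. For $\varphi$ locally Lipschitz on $[0,\infty)$, put
\[
b_\varphi(q)=\int\bigl[\varphi(q)-\varphi(f_x(q))\bigr]\,\nu(dx).
\]
This function is continuous, by \eqref{fbounds} and dominated convergence. The compensation formula shows that
\begin{equation}\label{dynkin}
\varphi(V_t(q))+\int_0^tb_\varphi(V_s(q))\,ds\quad\text{is a martingale.}
\end{equation}
Let $T_c(q)=\inf\{t:V_t(q)\le c\}$, which increases to $T_c:=T_c(\infty)$ as $q\to\infty$. Let $v_t(q)$ solve $\partial_tv_t=-\psi(v_t)$ with $v_0=q$. Taking $\varphi(q)=q$, and using the monotonicity and convexity of $\psi$, we obtain
\begin{equation}\label{hit}
\E\int_0^\infty\psi(V_s(q))\,ds\le q,\qquad \E T_c(q)\le\frac q{\psi(c)},\qquad \E V_t(q)\le v_t(q).
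\end{equation}
In particular, \eqref{grey} implies that $\E V_t\le v(t)<\infty$.

\section{The comparison}\label{Scomp}

\subsection{Finitely many merger events}

Fix $x^1,\ldots,x^L\in\Delta$, each with finitely many nonzero coordinates. Start from $N_0=n<\infty$ blocks and perform the corresponding mergers in turn. Let $N_l$ be the number of blocks after step $l$, and let $m_l=\E N_l$. For a single repeated $x$ with $x_0=0$, McSweeney and Pittel \cite{MP} studied this chain by comparing it with a deterministic iteration. The point of the next lemma is that the error in the mean does not accumulate.

\begin{lemma}\label{Lfinite}
For $1\le l\le L$ and $z\ge0$,
\[
\E z^{N_l}\le e^{m_l(z-1)},\qquad m_l\ge f_{x^l}(m_{l-1}),\qquad m_l-1\le f_{x^l}(m_{l-1}-1).
\]
\end{lemma}

The proof uses negative association. A random vector $Y$ is \emph{negatively associated} (NA) if
\[
\E[G(Y_I)G'(Y_{I'})]\le\E G(Y_I)\,\E G'(Y_{I'})
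\]
for all disjoint index sets $I,I'$ and all bounded nondecreasing $G,G'$. We need two facts from Joag-Dev and Proschan \cite{JP}. A sum of independent NA vectors is NA. If $Y$ is NA, then $\E\prod_jG_j(Y_j)\le\prod_j\E G_j(Y_j)$ whenever the $G_j\ge0$ are all nondecreasing or all nonincreasing.

\begin{proof}
\emph{Step 1: a resampling operation.} Fix $M\in\N$, and let $e_1,\ldots,e_M$ be the standard basis of $\R^M$. Given a probability vector $p$ and $x\in\Delta$ with finite support, let $c_1,c_2,\ldots$ be i.i.d.\ with law $p$, and put
\[
K_xp=x_0p+\sum_{i\ge1}x_ie_{c_i}.
\]
We claim that if $p$ is random and NA, then so is $K_xp$.

First let $p$ be deterministic. The vector $e_{c_i}$ is NA: after subtracting $G(0)$ and $G'(0)$, both functions are nonnegative on it and their product vanishes. Hence $K_xp$ is NA. Moreover, $\bar G(p_I):=\E G((K_xp)_I)$ depends only on $p_I$. It is nondecreasing, because if $p_I\le\tilde p_I$ we can couple the two samples so that $\{c_i=j\}\subset\{\tilde c_i=j\}$ for all $j\in I$. For random NA $p$, conditioning on $p$ now gives
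\[
\E\bigl[G((K_xp)_I)\,G'((K_xp)_{I'})\bigr]\le\E\bigl[\bar G(p_I)\,\bar G'(p_{I'})\bigr]\le\E\bar G(p_I)\;\E\bar G'(p_{I'}),
\]
which proves the claim.

\emph{Step 2: the generating function.} Give the blocks present after step $l$ independent uniform labels in $\{1,\ldots,M\}$, and let each earlier block inherit the label of the block containing it. We use the usual duality between coalescents and resampling \cite{BLG1}. Suppose that the labels after a merger $x$ are i.i.d.\ with law $p$. Then the labels $c_i$ of the color classes are i.i.d.\ with law $p$ and, given these, the labels before the merger are i.i.d.\ with law $K_xp$. Also, taking the empirical law of a sample of size $n$ is the operation $K_{x^*}$, where $x^*$ has $n$ coordinates equal to $1/n$. So the empirical law of the labels of the $n$ initial blocks is distributed as
\[
Y=K_{x^*}K_{x^1}\cdots K_{x^l}(1/M,\ldots,1/M).
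\]
This vector is NA by Step 1. The number $W=\sum_j\mathbf 1_{\{Y_j>0\}}$ of labels used therefore satisfies
\[
\E z^W\le\prod_{j=1}^M\bigl(1+(z-1)\P(Y_j>0)\bigr)\le e^{(z-1)\E W}.
\]
Now $W\le N_l\le n$, and $W=N_l$ with probability at least $1-n^2/M$. Letting $M\to\infty$ gives the first inequality. It also holds for $l=0$, since $z\le e^{z-1}$.

\emph{Step 3: the means.} Write $x=x^l$, so that $m_l=\E F_x(N_{l-1})$. By Step 2, $\E(1-x_i)^{N_{l-1}}\le e^{-x_im_{l-1}}$, and so $m_l\ge f_x(m_{l-1})$.

For the upper bound, let $0\le y<1$ and $b=-\log(1-y)$. Since $(1-y)b\le y$, concavity gives, for $q\ge0$,
\[
(1-y)(1-e^{-bq})\le1-e^{-(1-y)bq}\le1-e^{-yq}.
\]
Equivalently, $1-(1-y)^{1+q}\le y+1-e^{-yq}$, and this is also true for $y=1$. Summing over the coordinates of $x$, we get $F_x(1+q)\le1+f_x(q)$. As $F_x$ is concave on $[1,\infty)$, it follows that $m_l\le F_x(m_{l-1})\le1+f_x(m_{l-1}-1)$.
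\end{proof}

\subsection{Proof of Theorem~\ref{Tcomp}}

We prove \eqref{mean} and \eqref{pgf} in an arbitrary fixed environment. Let $n<\infty$. In the setting of Lemma~\ref{Lfinite}, iteration gives $V_t(n)\le\E^\pi N^n(t)\le1+V_t(n-1)$, as well as \eqref{pgf}.

The general case follows by approximation. Keep finitely many atoms in $(0,t]$ and finitely many coordinates of each, and let $\eta$ be the sum of the squares of the deleted coordinates. The deletion changes the law of $N^n(t)$ by at most $\binom n2\eta$ in total variation, and it changes $V_t(q)$ by at most $q^2\eta/2$. Next, over a gap of length $r$ between the remaining atoms, replace the pairwise mergers by $k$ atoms $x=(\sqrt{ar/k},0,\ldots)$. Each of these merges exactly one given pair with probability $ar/k+O(k^{-3/2})$, and causes a larger merger with probability $O(k^{-3/2})$. Also $f_x(q)=q-arq^2/(2k)+O(k^{-3/2})$, locally uniformly in $q$. So both the law of $N^n(t)$ and $V_t(q)$ converge to the correct limits as $k\to\infty$. This proves \eqref{mean} and \eqref{pgf} for finite $n$.

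Monotone convergence extends them to $n=\infty$. If $V_t=\infty$, then $\E^\pi2^{-N(t)}\le e^{-V_t(n)/2}\to0$, so $N(t)=\infty$ almost surely.

Expanding \eqref{pgf} at $z=1$, and using Chernoff's bound, we obtain
\begin{equation}\label{chernoff}
\Var^\pi N^n(t)\le m,\qquad \P^\pi\bigl(|N^n(t)-m|\ge y\bigr)\le2\exp\Bigl(-\frac{y^2}{2(m+y)}\Bigr).
\end{equation}

We turn to \eqref{lil}. Fix an environment in which $V_t<\infty$ for all $t>0$, and fix $0<\eps<1/5$. Let
\[
q_k=(1+\eps)^k,\quad I_k=\{t>0:q_k\le V_t<q_{k+1}\},\quad y_k=(1+\eps)\sqrt{2q_k\log k},\quad y_k'=\frac{y_k}{1-5\eps}.
\]
By \eqref{mean} and \eqref{chernoff}, for large $k$ and all $t\in I_k$,
\begin{equation}\label{onetime}
\P^\pi(|N(t)-V_t|\ge y_k)\le k^{-1-\eps/2}.
\end{equation}

To get a maximal inequality, we show that a deviation persists within $I_k$. Let $s\le t$ be in $I_k$, and put $\chi(q)=q-V_{s,t}(q)$. Since $V_{s,t}$ is Bernstein, $\chi'$ is nondecreasing and concave, with $\chi'(0)=0$. Therefore
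\[
\chi'(2V_s)\le2\chi'(V_s)\le4\chi(V_s)/V_s\le4\eps .
\]
So $V_{s,t}$ has slope at least $1-4\eps$ on $[0,2V_s]$. Take $k$ so large that $y_k'\le q_k$, and condition on $N(s)=n$, where $|n-V_s|\ge y_k'$. By \eqref{mean} in the shifted environment, the conditional mean of $N(t)$ is at a distance $d\ge(1-4\eps)y_k'-1=y_k+\eps y_k'-1$ from $V_t$. Its conditional variance is at most $V_t+d$. The conditional probability that $|N(t)-V_t|<y_k$ is thus at most $(V_t+d)/(d-y_k)^2$, which is less than $1/2$ for large $k$.

Now take a finite subset of $I_k$ with largest element $t$, and apply the Markov property at the first $s$ in this set for which $|N(s)-V_s|\ge y_k'$. By \eqref{onetime}, such an $s$ exists with probability at most $2k^{-1-\eps/2}$. By right-continuity,
\[
\P^\pi\Bigl(\sup_{s\in I_k}|N(s)-V_s|>y_k'\Bigr)\le2k^{-1-\eps/2}.
\]
The Borel--Cantelli lemma gives the first part of \eqref{lil}, since $\eps$ is arbitrary. In particular, $N(t)\sim V_t$.

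Finally, \eqref{Vrecip} gives $at/2\le1/V_t\le at/2+U(0,t)$. In the Poisson environment $U(0,\cdot)$ is a subordinator without drift, so $U(0,t)/t\to0$ almost surely as $t\to0$ \cite[Chapter III]{Ber}. Hence $tV_t\to2/a$. \qed

\section{Capacity and coming down from infinity}\label{Scap}

In this section $a=0$. If $\mu$ is admissible and $\varphi$ is its distribution function, then $\cE(\mu)=\int b_\varphi\,d\mu$. The first half of the next lemma adapts the truncation and maximum principle of classical potential theory; see \cite{BPP} for related two-sided capacity bounds for Markov chains. Lyapunov functions were applied to coalescents in \cite{SchLa,SchXi,HM}.

\begin{lemma}\label{Lcap}
If $\mu$ is admissible and supported on $[1,q_0]$, then $4\,\cE(\mu)\,\E T_1(q_0)\ge1$. Moreover,
\[
\E T_2\le\Capa(\Xi)\le4\,\E T_1 .
\]
\end{lemma}

\begin{proof}
The set $A=\{q\ge0:b_\varphi(q)\le2\cE(\mu)\}$ is closed and contains $[0,1]$. By Markov's inequality, $\mu(A)\ge1/2$. Let $\tilde\varphi(q)=\mu(A\cap[0,q])$. For $q\ge0$, let $q^*$ be the largest point of $A\cap[0,q]$. Then $\tilde\varphi(q)=\tilde\varphi(q^*)$ and $f_x(q)\ge f_x(q^*)$, so
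\[
b_{\tilde\varphi}(q)\le b_{\tilde\varphi}(q^*)\le b_\varphi(q^*)\le2\cE(\mu).
\]
Stopping \eqref{dynkin} at $T_1(q_0)$ gives $1/2\le\tilde\varphi(q_0)\le2\cE(\mu)\,\E T_1(q_0)$. This proves the first claim and the upper bound on the capacity.

For the lower bound, let $g(q)=1\wedge(q-1)_+$ and $H(q)=\E\int_0^\infty g(V_t(q))\,dt$. Then $H$ is nondecreasing, vanishes on $[0,1]$, and satisfies $H(q)\ge\E T_2(q)$. For $p<q$ we have $H(q)-H(p)\le(q-p)\E T_1(q)$, so $H$ is locally Lipschitz by \eqref{hit}. The Markov property and \eqref{dynkin} give
\[
\E\int_0^tg(V_s(q))\,ds=H(q)-\E H(V_t(q))=\E\int_0^tb_H(V_s(q))\,ds .
\]
Dividing by $t$ and letting $t\to0$, we find that $b_H=g\le1$. For $q_0>2$, the admissible measure $dH/H(q_0)$ on $[1,q_0]$ therefore has energy at most $1/H(q_0)$. Thus $\Capa(\Xi)\ge\E T_2(q_0)$, and we let $q_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tcap}]
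Assume (i). Then $V_1<\infty$ by Theorem~\ref{Tcomp}, and so $T_1<\infty$ almost surely by \eqref{hit}. Choose $t$ with $\P(V_t>1)\le1/2$. We have $V_{(k+1)t}\le V_{kt,(k+1)t}(\infty)$, and the variables on the right are independent copies of $V_t$. Hence $\P(T_1>kt)\le2^{-k}$, and (iii) follows from Lemma~\ref{Lcap}.

Assume (iii). Then $T_2<\infty$ almost surely, and $V_t\to0$ as $t\to\infty$ by \eqref{hit}. So (ii) follows from \eqref{ext}.

Assume (ii). By \eqref{ext} and Theorem~\ref{Tcomp}, $\P(N(t)<\infty)>0$ for some $t$. When $\Xi(\Delta_f)=0$, the coalescent either comes down from infinity or almost surely has infinitely many blocks at all times \cite[Lemma 31]{SchXi}. This gives (i).

It remains to estimate $\E\zeta$. Write $|\Xi|=\Xi(\Delta)$. Two given blocks merge at rate $|\Xi|$. Hence $\E\zeta\ge1/|\Xi|$, and $n$ blocks merge into one in expected time at most $(n-1)/|\Xi|$. The stopping time $T_2$ is determined by $\pi$, so $\E^\pi N(T_2)\le3$ on $\{T_2<\infty\}$ by \eqref{mean}. Therefore $\E\zeta\le\E T_2+2/|\Xi|$. The uniform law on $[1,2]$ has energy at most $\psi(2)\le2|\Xi|$, so $2/|\Xi|\le4\Capa(\Xi)$. Thus $\E\zeta\le5\Capa(\Xi)$.

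If $t<T_2$, then $m=\E^\pi N(t)>2$. When $m$ is finite, \eqref{pgf} with $z=1/m$ gives $\P^\pi(N(t)=1)\le me^{1-m}\le3/4$; otherwise this probability is $0$. Hence $\E T_2\le4\E\zeta$. Also $\psi(1)\ge|\Xi|/3$, so \eqref{hit} gives $\E T_1\le\E T_2+6/|\Xi|\le10\,\E\zeta$. Lemma~\ref{Lcap} completes the proof.
\end{proof}

\begin{remark}\label{Rgrey}
Suppose that $\nu(x_0<\eps)<\infty$ for some $\eps\in(0,1)$, as is the case for every $\Lambda$-coalescent. Then the conditions of Theorem~\ref{Tcap} are equivalent to \eqref{grey}. Sufficiency of \eqref{grey} was noted after \eqref{hit}. For necessity, discard the finite part of $\nu$ on $\{x_0<\eps\}$, so that $f_x(q)\ge\eps q$. Let $G=\int_1^{q_0}dq/\psi(q)$ and take $\mu(dq)=dq/(G\psi(q))$ on $[1,q_0]$. By \eqref{H1}, $b_\varphi(q)\le\psi(q)/(G\psi(\eps q))\le1/(\eps^2G)$. So the capacity is at least $\eps^2G$ for every $q_0$.
\end{remark}

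\section{Deterministic speeds}\label{Sspeed}

In this section $a=0$, and $C$ denotes an absolute constant whose value may change. The hypothesis of each part of Theorem~\ref{Tspeed} implies coming down from infinity. By \eqref{lil}, we may therefore replace $N(t)$ by $V_t$ throughout. Differentiating $\log h(v_s(q))$ shows that
\begin{equation}\label{kappa}
\int_0^t\kappa(v_s(q))\,ds=\log\frac{h(q)}{h(v_t(q))}.
\end{equation}

\subsection{Identification of the speed}

While $h$ stays nearly constant, the drift is too weak to absorb the noise. The next lemma makes this precise.

\begin{lemma}\label{Lvar}
There are absolute constants $\theta\in(1,2]$ and $\eta_0,c_0>0$ with the following property. If $h(v_t(q))\ge h(q)/\theta$ and $S:=\int_0^t\sigma^2(v_s(q))\,ds\le\eta_0$, then $R_t=V_t(q)/v_t(q)$ satisfies
\[
\E\bigl[(R_t-1)^2+(R_t-1)^4\bigr]\le CS,\qquad \Var R_t\ge c_0S .
\]
\end{lemma}

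\begin{proof}
Write $v_s=v_s(q)$ and assume that $S\le1$. The process $R$ is bounded on $[0,t]$, and
\[
R_s=1-\int_0^sA_r\,dr+M_s,\qquad A_r=R_r\bigl(h(R_rv_r)-h(v_r)\bigr),
\]
where $M$ is a centered martingale with $\E M_s^2=\E\int_0^sR_r^2\sigma^2(R_rv_r)\,dr$. For $\phi(r)=(r-1)_+^4$,
\[
\frac d{ds}\E\phi(R_s)=\E\int\Bigl[\phi\bigl(R_s-R_s\rho_x(R_sv_s)\bigr)-\phi(R_s)+R_s\rho_x(v_s)\phi'(R_s)\Bigr]\nu(dx).
\]
The integral vanishes if $R_s\le1$. If $R_s>1$, it can only increase when $\rho_x(R_sv_s)$ is replaced by $\rho_x(v_s)$. By Taylor's formula it is then at most $\frac12\phi''(R_s)R_s^2\sigma^2(v_s)\le48(1+\phi(R_s))\sigma^2(v_s)$. Gronwall's lemma gives $\E\phi(R_s)\le CS$ for $s\le t$. Next, $(R_s-1)A_s\ge0$, so \eqref{H1} gives
\[
\frac d{ds}\E(R_s-1)^2\le\sigma^2(v_s)\,\E(1\vee R_s)^4\le C\sigma^2(v_s).
\]
This proves the first bound, at all times $s\le t$.

By \eqref{H2}, $|A_s|\le\kappa(v_s)\bigl(|R_s-1|+|R_s-1|^2\bigr)$. The first bound and \eqref{kappa} show that $\int_0^tA_s\,ds$ has $L^2$ norm at most $C\sqrt S\log\theta$. If $\eta_0$ is small, then $\P(R_s\ge1/2)\ge1/2$, and so
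\[
\E M_t^2\ge\int_0^t\sigma^2(v_s)\,\E(1\wedge R_s)^4\,ds\ge S/32 .
\]
The second bound follows by choosing $\theta$ close enough to $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tspeed}(i)]
We have $V_t/w(t)\to1$ in probability, and hence $w(t)\to\infty$. Recall that $V_t=V_{s,t}(V_s)$ and that $V_{s,t}(q)$ has the law of $V_{t-s}(q)$. By \eqref{loglip},
\begin{equation}\label{star}
\frac{V_{t-s}(w(s))}{w(t)}\to1\quad\text{in probability as }t\to0,\text{ uniformly in }s\in(0,t].
\end{equation}
Call a pair $0<s\le t$ \emph{short} if $h(v_{t-s}(w(s)))\ge h(w(s))/\theta$. We claim that, uniformly over short pairs,
\begin{equation}\label{short}
S(s,t):=\int_0^{t-s}\sigma^2(v_r(w(s)))\,dr\to0\qquad\text{as }t\to0.
\end{equation}
Otherwise, decreasing $t$ if necessary, we find a sequence of short pairs with $t\to0$ along which $S(s,t)$ equals a fixed $\eta\in(0,\eta_0]$. Put
\[
R=\frac{V_{t-s}(w(s))}{v_{t-s}(w(s))},\qquad \gamma=\frac{w(t)}{v_{t-s}(w(s))}.
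\]
By Lemma~\ref{Lvar}, $R$ is bounded in $L^4$. By \eqref{star}, $R/\gamma\to1$ in probability. So the numbers $\gamma$ are bounded and $R-\gamma\to0$ in $L^2$. This contradicts $\Var R\ge c_0\eta$, and proves \eqref{short}. Lemma~\ref{Lvar} now shows that $R\to1$ in $L^2$, and hence $\gamma\to1$, uniformly over short pairs.

Fix $0<\eps<\frac12\log\theta$. Take $t$ so small that $w\ge1$ on $(0,t]$ and $|\log\gamma|\le\eps$ for all short pairs in $(0,t]$. Given $s<t$, set $r_0=s$, and let $r_{j+1}$ be the largest time in $[r_j,t]$ such that $(r_j,r_{j+1})$ is short. Put $h_j=h(w(r_j))$. By \eqref{H1}, we always have $h_{j+1}\le e^\eps h_j$, and $h_{j+1}\le\theta^{-1/2}h_j$ if $r_{j+1}<t$. Since $h_j\ge h(1)$, the sequence reaches $t$ after a finite number $L$ of steps, and $\sum_{j=1}^L1/h_j\le C/h(w(t))$. By \eqref{H3},
\[
\biggl|\int_{w(r_{j+1})}^{w(r_j)}\frac{dp}{\psi(p)}-(r_{j+1}-r_j)\biggr|\le\frac{2\eps}{h_{j+1}},
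\qquad\text{so}\qquad
\biggl|\int_{w(t)}^{w(s)}\frac{dp}{\psi(p)}-(t-s)\biggr|\le\frac{C\eps}{h(w(t))}.
\]
Letting $s\to0$ proves \eqref{grey} and gives $h(w(t))\,\bigl|\int_{v(t)}^{w(t)}dp/\psi(p)\bigr|\le C\eps$. By \eqref{H3} again, $w\sim v$.
\end{proof}

\subsection{Convergence in probability}

From now on assume \eqref{grey}. Write $\la(t)=h(v(t))$, which tends to $\infty$ as $t\to0$, and $\bar\nu=ds\otimes\nu(dx)$. Given $t$, define $t_j$ by $\la(t_j)=\la_j:=\theta^j\la(t)$, $j\ge0$. Set
\[
\alpha(t)=\int_{t_1}^t\sigma^2(v(s))\,ds,\qquad
\beta(t)=\bar\nu\{(s,x):0<s\le t,\ \la(t)D_x(v(s))>1\}.
\]
Taking $p=f_x(q)$ in \eqref{H3} gives
\begin{equation}\label{zrho}
\frac z{1+z}\le\rho_x(q)\le z,\qquad\text{where }z=h(q)D_x(q).
\end{equation}

\begin{lemma}\label{Lab}
If $\alpha(t)\to0$ and $\beta(t)\to0$ as $t\to0$, then $J(t)\to0$.
\end{lemma}

\begin{proof}
Let $s\in(t_{k+1},t_k]$ and $D=D_x(v(s))$. If $\la_kD\le1$, then $z=\la(s)D\le2$, and \eqref{zrho} gives $\la_0D\le3\theta^{-k}\rho_x(v(s))$. Otherwise let $j\le k$ be the least index with $\la_jD>1$. Then $s\le t_j$ and $1\wedge\la_0D\le\theta^{1-j}$. Hence $J(t)\le9\sum_{j\ge0}\theta^{-2j}\bigl(\alpha(t_j)+\beta(t_j)\bigr)$.
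\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tspeed}(ii)]
\emph{Necessity.} We may use \eqref{star} and \eqref{short} with $w=v$. The latter gives $\alpha(t)\to0$. Suppose that $\beta(t)\ge\eta>0$ along a sequence $t\to0$. Choose a subset $\Gamma$ of the set defining $\beta(t)$ with $\bar\nu(\Gamma)=\eta$, and let $E=\{V_t\le\frac34v(t)\}$. The Mecke formula \cite[Theorem 4.1]{LP} and the Cauchy--Schwarz inequality give
\begin{equation}\label{mecke}
\int_\Gamma\P\bigl(V_{s,t}(f_x(V_s))\le\tfrac34v(t)\bigr)\,d\bar\nu=\E[\pi(\Gamma)\mathbf 1_E]\le\sqrt{(\eta+\eta^2)\P(E)}\to0 .
\end{equation}
On the other hand, for $(s,x)\in\Gamma$ we have $f_x(v(s))=v\bigl(s+D_x(v(s))\bigr)\le v(s+1/\la_0)$. By \eqref{loglip},
\[
V_{s,t}(f_x(V_s))\le\Bigl(1\vee\frac{V_s}{v(s)}\Bigr)\,V_{s,t}\bigl(v(s+1/\la_0)\bigr).
\]
By \eqref{star}, the ratio of the right-hand side to $v(t+1/\la_0)$ tends to $1$ in probability, uniformly in $s$. By \eqref{H3}, $v(t+1/\la_0)\le v(t)/2$. So the left-hand side of \eqref{mecke} tends to $\eta$, a contradiction. Thus $\beta(t)\to0$, and Lemma~\ref{Lab} applies.

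\emph{Sufficiency.} Let $\tau(t)=\inf\{r:V_r<v(t)\}$ and $g(p)=\int[1\wedge\la(t)D_x(p)]^2\,\nu(dx)$. We first show that
\begin{equation}\label{occ}
\E\int_0^{\tau(t)}g(V_s)\,ds\le CJ(t).
\end{equation}
From $D_x(p)=\int_{1-\rho_x(p)}^1dy/(yh(py))$ and \eqref{H1}, we get $g(p')\le16g(p)$ whenever $p/4\le p'\le p$. By \eqref{hit} and the strong Markov property, the expected time that $V$ spends in $[p,2p)$ is at most $2p/\psi(p)\le16\int_{2p}^{4p}dr/\psi(r)$. Summing over $p=2^jv(t)$, $j\ge0$, bounds the left-hand side of \eqref{occ} by $256\int_{v(t)}^\infty g(r)\,dr/\psi(r)=256J(t)$.

Since $V$ moves only by jumps and $u(V_{0+})=0$,
\[
u(V_r)=\sum_{(s,x)\in\pi,\ 0<s\le r}D_x(V_{s-}),\qquad\text{while}\qquad r=\int_0^rds\int\nu(dx)\,\frac{\rho_x(V_s)}{h(V_s)}.
\]
By \eqref{occ}, outside an event of probability at most $CJ(t)$, every term of the sum up to time $\tau(t)$ is at most $1/\la_0$. Then $\la_0u(V_r)=\sum1\wedge\la_0D_x(V_{s-})$ for $r\le\tau(t)$. After compensation, this last sum is a martingale whose supremum up to $\tau(t)$ has second moment at most $CJ(t)$, by \eqref{occ} and Doob's inequality. Its compensator differs from $\la_0r$ by the $\bar\nu$-integral of
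\[
\xi(s,x)=1\wedge\la_0D-\la_0\rho_x(V_s)/h(V_s),\qquad D=D_x(V_s).
\]
For $s<\tau(t)$ we have $h(V_s)\ge\la_0$, so $\xi\ge0$ by \eqref{zrho}. If $\la_0D>1$, then $\xi\le(1\wedge\la_0D)^2$. Otherwise, let $j\ge0$ be the largest index with $\la_j\le h(V_s)\wedge D^{-1}$. Then $s\le\tau(t_j)$, and \eqref{zrho} gives
\[
\xi\le\la_0D\,\bigl(1\wedge h(V_s)D\bigr)\le\theta^{1-j}(1\wedge\la_jD)^2 .
\]
By \eqref{occ}, the integral of $\xi$ up to $\tau(t)$ has expectation at most $C\sum_j\theta^{-j}J(t_j)$, which tends to $0$.

We have shown that $\la(t)\sup_{r\le\tau(t)}|u(V_r)-r|\to0$ in probability. Since $u(V_{\tau(t)-})\le t\le u(V_{\tau(t)})$, also $\la(t)|\tau(t)-t|\to0$ in probability. Fix $c>1$, and define $t^\pm$ by $v(t^\pm)=c^{\mp1}v(t)$. By \eqref{H1} and \eqref{H3}, $\la(t^\pm)|t^\pm-t|$ is bounded away from $0$. So $\tau(t^-)<t<\tau(t^+)$ with probability tending to one, and on this event $v(t)/c\le V_t\le cv(t)$.
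\end{proof}

\subsection{Almost sure convergence}

The condition in (iii) is of the same type as Prokhorov's block criterion for the strong law of large numbers. By independence and the Borel--Cantelli lemmas, it says that $X_k\to0$ almost surely.

For an interval $I$ and a function $g\ge0$ that is $\bar\nu$-integrable on $I\times\Delta$, let $\Sigma_I(g)$ be the sum of $g$ over the atoms with time in $I$, and let $X_I(g)=\Sigma_I(g)-\E\Sigma_I(g)$. Put $g_c(s,x)=\rho_x(cv(s))$, so that $X_k=X_{B_k}(g_1)$. By \eqref{H2} and \eqref{kappa},
\begin{equation}\label{blockdrift}
(1-1/c)\log2\le\int_{B_k}\bigl[h(cv(s))-h(v(s))\bigr]ds\le(c-1)\log2 .
\end{equation}
The process $y(t)=\log(V_t/v(t))$ has no upward jumps, and for $0<s<t$,
\begin{equation}\label{yeq}
y(t)-y(s)=\int_s^th(v(r))\,dr+\sum_{(r,x)\in\pi,\ s<r\le t}\log\bigl(1-\rho_x(V_{r-})\bigr).
\end{equation}
We will use that $-\log(1-\rho)\ge\rho$, and that $-\log(1-\rho)\le\rho+\rho^2$ for $\rho\le1/2$.

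\begin{lemma}\label{Lfkg}
Let $0\le g'\le g$, and suppose that $\Var X_{B_k}(g)\to0$. Fix a sign $\pm$ and $\eps>0$. If $\limsup_k\pm X_{B_k}(g)<\eps$ almost surely, then $\limsup_k\sup_t\pm X_{B_k\cap(0,t]}(g')\le3\eps$ almost surely.
\end{lemma}

\begin{proof}
Let $B=B_k$, with $k$ so large that $\Var X_B(g)\le\eps^2/2$. Chebyshev's inequality and the Markov property at the first passage time give
\[
\P\Bigl(\sup_t\pm X_{B\cap(0,t]}(g')>3\eps\Bigr)\le2\,\P(\pm X_B(g')>2\eps).
\]
The events $\{\pm X_B(g')>2\eps\}$ and $\{\pm X_B(g-g')>-\eps\}$ are both increasing in $\pi$ or both decreasing. So they are positively correlated, by the Harris--FKG inequality \cite[Theorem 20.4]{LP}. The second has probability at least $1/2$. Hence $\P(\pm X_B(g')>2\eps)\le2\P(\pm X_B(g)>\eps)$. These probabilities are summable in $k$ by the second Borel--Cantelli lemma, and the first one concludes the proof.
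\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tspeed}(iii)]
\emph{Necessity.} Suppose that $y(t)\to0$ almost surely. By \eqref{zrho} and part (ii), $\Var X_k\le4J(s_k)\to0$. Fix $0<\eps<1/2$. At all atoms close enough to time $0$ we have $g_{1-\eps}\le\rho_x(V_{r-})\le g_{1+\eps}\wedge\frac12$. So \eqref{yeq} gives
\[
\Sigma_{B_k}(g_{1-\eps})-o(1)\le\int_{B_k}h(v(r))\,dr\le\Sigma_{B_k}(g_{1+\eps}+g_{1+\eps}^2)+o(1).
\]
The left inequality and \eqref{blockdrift} show that $\limsup_kX_{B_k}(g_{1-\eps})<2\eps$. Since $g_1\le2g_{1-\eps}$, Lemma~\ref{Lfkg} gives $\limsup_kX_k\le12\eps$. As $\eps$ is arbitrary, $\limsup_kX_k\le0$.

Now let $g'=g_{1+\eps}-g_1+g_{1+\eps}^2$, so that $0\le g'\le3g_1$. Lemma~\ref{Lfkg} gives $\limsup_kX_{B_k}(g')\le0$, and $\E\Sigma_{B_k}(g')\le\eps+o(1)$ by \eqref{blockdrift}. The right inequality reads $X_k\ge-\Sigma_{B_k}(g')-o(1)$. Hence $\liminf_kX_k\ge-\eps$, and so $X_k\to0$.

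\emph{Sufficiency.} Suppose that $X_k\to0$ almost surely. Since $0\le g_1\le1$, we have $|\E e^{iX_k}|\le\exp(-\frac13\Var X_k)$. Thus $\Var X_k\to0$, and so $\alpha(t)\to0$. By Lemma~\ref{Lfkg}, whenever $g'\ge0$ is bounded by a multiple of $g_1$,
\begin{equation}\label{osc}
\sup_{I\subset B_k}|X_I(g')|\to0\quad\text{almost surely},
\end{equation}
where $I$ ranges over intervals. In particular, only finitely many atoms in $(0,1]$ have $g_1>1/2$, so the set $\{0<s\le1,\ g_1>1/2\}$ has finite $\bar\nu$-measure. By \eqref{zrho}, $\beta(t)\to0$. Lemma~\ref{Lab} and part (ii) now show that $y(t)\to0$ in probability, and hence almost surely along some sequence of times tending to $0$.

We finish with a last-exit argument, in the spirit of \cite[Lemma 10]{BBL1}. Fix $c\in(1,2]$ and suppose that $y(t)>\log c$. Let $s=\sup\{r<t:y(r)\le\log c\}$. Then $s>0$ by the preceding paragraph, and $y(s)\le\log c$. By \eqref{yeq},
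\[
y(t)\le\log c-X_{(s,t]}(g_c)-\int_s^t\bigl[h(cv(r))-h(v(r))\bigr]dr .
\]
Split $(s,t]$ along the intervals $B_k$. For small $t$, each complete interval contributes a negative amount, by \eqref{blockdrift} and \eqref{osc}. The incomplete ones, of which there are at most two, contribute at most $o(1)$. Hence $\limsup_{t\to0}y(t)\le\log c$.

Similarly, fix $c\in[1/2,1)$, suppose that $y(t)<\log c$, and let $s=\sup\{r<t:y(r)\ge\log c\}>0$. Then $V_{s-}\ge cv(s)$, so an atom $x$ at time $s$ leaves $V_s\ge f_x(cv(s))$. For small $t$ all atoms in $(0,t]$ have $g_c\le1/2$, and therefore
\[
y(t)\ge\log c-X_{[s,t]}(g_c+g_c^2)+\int_s^t\bigl[h(v(r))-h(cv(r))-\sigma^2(cv(r))\bigr]dr .
\]
Each complete interval contributes at least $(1-c)\log2-o(1)>0$, and the incomplete ones at least $-o(1)$. Hence $\liminf_{t\to0}y(t)\ge\log c$. Letting $c\to1$ in both bounds completes the proof.
\end{proof}

\appendix
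\section*{Appendix: A family of examples}

Let $r_{ij}\ge0$, $1\le i\le j$, satisfy $r_{ii}>0$ and $r_i:=\sum_jr_{ij}<\infty$. Let $4\le n_1<n_2<\cdots$ be integers with $\sum_ir_i/n_i<\infty$. Let $x^{ij}\in\Delta$ have exactly $n_i$ nonzero coordinates, all equal, and $x^{ij}_0=n_i/(2n_{j+1})$. Define $\nu$ by putting mass $r_{ij}$ at $x^{ij}$. Since $\|x^{ij}\|^2\le1/n_i$, the corresponding measure $\Xi$ is finite. It has $a=0$ and $\Xi(\Delta_f)=0$. By \eqref{f} and \eqref{fbounds}, the function $f_{ij}=f_{x^{ij}}$ satisfies
\begin{equation}\label{fij}
\max\Bigl(x_0^{ij}q,\ \frac q{1+q/n_i}\Bigr)\le f_{ij}(q)\le x_0^{ij}q+n_i,\qquad\text{so}\qquad f_{ij}(2n_{j+1})\le2n_i .
\end{equation}
For a finitely supported sequence $\mathbf m=(m_k)_{k\ge1}$ of nonnegative numbers, put
\[
Q(\mathbf m)=\sum_{i\le j}r_{ij}(m_i+\cdots+m_j)^2 .
\]

\begin{proposition}\label{Pex}
Suppose that $(n_k)$ grows so fast that $\sum_ir_in_i^{-1/2}\le1$ and
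\[
\ell_k:=\log\bigl(n_{k+1}^{1/2}/n_k^2\bigr)\ge\bigl(1+(r_1+\cdots+r_k)\log n_k\bigr)/r_{kk}\qquad\text{for all }k.
\]
Then the coalescent comes down from infinity if and only if $Q_*:=\inf\{Q(\mathbf m):\sum_km_k=1\}>0$.
\end{proposition}

\begin{proof}
Let $\mu$ be admissible. Put $m_0=\mu([1,2n_1])$ and $m_k=\mu((2n_k,2n_{k+1}])$. By \eqref{fij}, $f_{ij}(q)<p$ whenever $2n_i<p<q\le2n_{j+1}$. Hence $\cE(\mu)\ge\frac12Q_*(1-m_0)^2$. Lemma~\ref{Lcap} and \eqref{hit}, applied to the normalized restriction of $\mu$ to $[1,2n_1]$, also give $\cE(\mu)\ge m_0^2\psi(1)/(8n_1)$. So $Q_*>0$ implies that $\Capa(\Xi)<\infty$.

Conversely, given $\mathbf m$ of total mass $1$, let $\mu$ have density $m_k/(\ell_kq)$ on $A_k=[n_k^2,n_{k+1}^{1/2}]$. For $q\in A_k$, we bound the $\mu$-measure of $[f_{ij}(q),q]$ using \eqref{fij}.
\begin{itemize}
\item If $i\le k\le j$, then $f_{ij}(q)\ge n_i/2\ge n_i^{1/2}$, so the measure is at most $m_i+\cdots+m_j$.
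\item If $j<k$, then $f_{ij}(q)\ge q/n_k\ge n_k$, so the measure is at most $m_k(\log n_k)/\ell_k$.
\item If $i>k$, then $f_{ij}(q)\ge q/(1+n_i^{-1/2})$, so the measure is at most $m_kn_i^{-1/2}/\ell_k$.
\end{itemize}
By the growth conditions, the last two cases together contribute at most $r_{kk}m_k$ to $b_\varphi(q)$. Therefore $\cE(\mu)\le2Q(\mathbf m)$, and $Q_*=0$ implies that $\Capa(\Xi)=\infty$. Theorem~\ref{Tcap} concludes the proof.
\end{proof}

For instance, take any infinite sequence of finite rooted trees with positive edge resistances. Identify the roots, and number the leaves in planar order, one tree after another. The leaves that descend from a given edge then form an interval. Let $r_{ij}$ be the total resistance of the edges for which this interval is $\{i,\ldots,j\}$. Then $Q(\mathbf m)$ is the energy of the flow from the root that delivers $m_k$ to leaf $k$. By Thomson's principle, the coalescent comes down from infinity if and only if the root-to-leaves effective conductances of the trees are summable.

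\begin{coro}\label{Chm}
There is a $\Xi$-coalescent with $a=0$ and $\Xi(\Delta_f)=0$ that comes down from infinity although \eqref{HMcond} fails. It has no deterministic speed, even in probability.
\end{coro}

\begin{proof}
In Proposition~\ref{Pex}, take $r_{kk}=k^2$ and $r_{ij}=0$ for $i<j$, and require also that $n_k\ge\exp\exp(k^3)$. Then $Q_*=(\sum_kk^{-2})^{-1}>0$, so the coalescent comes down from infinity. Since $F_x(n)\ge1\vee f_x(n)$, \eqref{fij} gives $-\log(F_{x^{kk}}(n)/n)\le\min(\log n,n/n_k)$. Hence
\[
\frac{\delta(n)}n\le\log n\sum_{k:\,n_k\le n^2}k^2+\sum_kk^2n_k^{-1/2}=O(\log n\,\log\log n),
\]
and $\sum_n1/\delta(n)=\infty$. In the same way, $\rho_{x^{kk}}(q)\le\min(1,q/n_k)$ gives $h(q)=O(\log\log q)$. So \eqref{grey} fails, and Theorem~\ref{Tspeed}(i) applies.
\end{proof}

The other possibility raised in \cite{Lim} also occurs: $v$ can be finite while $N(t)/v(t)\to0$. Take $n_k=2^{2^k}$, $r_{kk}=k^22^k$ and $r_{ij}=0$ for $i<j$. We have $\rho_{x^{kk}}(q)\asymp\min(1,q/n_k)$, uniformly in $k$ and $q$. So $h\asymp k^22^k$ on $[n_k,n_{k+1}]$, and $u(n_k)\asymp1/k$. Thus \eqref{grey} holds, and $\log\log v(t)\asymp1/t$ as $t\to0$. On the other hand, \eqref{fij} gives
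\[
\E T_{2n_k}\le\sum_{j\ge k}1/r_{jj}\le2^{1-k}k^{-2}.
\]
By Markov's inequality and the Borel--Cantelli lemma, $V_{2^{-k}}\le2n_k$ for all large $k$. Hence $\log N(t)=O(1/t)$, and $N(t)/v(t)\to0$ almost surely. By Theorem~\ref{Tspeed}(i), this coalescent has no deterministic speed either.

\end{document}
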